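\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wg}{\widehat{\fg}}
\newcommand{\wn}{\widehat{\fn}}
\newcommand{\wR}{\widehat{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
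\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sch}{\operatorname{sch}}
\newcommand{\sdim}{\operatorname{sdim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\boxtimes}
\newcommand{\btl}{\boxtimes^{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Integrable modules over affine Lie superalgebras\\ and the Verlinde formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section*{Abstract}
Verlinde's formula recovers the fusion rules of integrable modules over an affine Lie algebra from the modular behaviour of their characters. Over an affine Lie superalgebra $\wg$ such modules are in general not completely reducible, and their supercharacters are only mock modular. We prove a Verlinde formula for all basic Lie superalgebras $\fg$ (with real parameter in the case of $D(2,1;a)$) and all positive integrable levels.

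The finitely generated integrable modules with finite-dimensional energy subspaces form a rigid braided tensor category. Its fusion ring is the quotient of the ring of supercharacters of $\fg$ by the ideal of an explicit set $\cZ$, stratified by atypicality; in one series of cases $2$ has to be inverted. The value of a module at a point of $\cZ$ is the limit, as $\tau\to0$, of the ratio of its supercharacter to that of the vacuum. Thus the supercharacters determine the fusion rules.

\section{Introduction}

Let $\fg$ be a basic Lie superalgebra, with the sign of its invariant form chosen so that the dual Coxeter number $h^\vee$ is non-negative. Let $\fg^\#$ be the sum of those simple ideals of $\fg_{\bar0}$ whose roots have positive square length. A module over the affinization $\wg$ is \emph{integrable} if it is integrable over $\wg^\#$, and \emph{ordinary} if its energy is bounded below and its energy subspaces are finite-dimensional. We fix a level $K>0$ at which the irreducible vacuum module $V$ is integrable, and denote by $\cC$ the category of finitely generated ordinary integrable modules of level $K$.

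If $\fg$ is a Lie algebra, then $\cC$ is semisimple and its characters span a representation of $SL_2(\ZZ)$. Verlinde \cite{V88} predicted that the multiplicities $N_{XY}^Z$ in the fusion product $X\bt Y$ of irreducible modules are the unique solution of the equations
\begin{equation}\label{0.1}
\sum_Z N_{XY}^Z\,d_z(Z)=d_z(X)\,d_z(Y).
\end{equation}
Here $z$ labels the columns of the modular $S$-matrix, and $d_z(X)=S_{X,z}/S_{V,z}$. The labels $z$ can be viewed as points of the Cartan subalgebra, and then
\begin{equation}\label{0.2}
d_z(X)=\lim_{y\downarrow0}\frac{\sch X(iy,z)}{\sch V(iy,z)}.
\end{equation}
Proofs may be found in \cite{F94}, \cite{T95}, \cite{H08}.

For Lie superalgebras with isotropic roots there is, as a rule, no $S$-matrix. Kac and Wakimoto expressed the supercharacters of tame integrable modules through mock theta functions, and restored modular invariance by a non-holomorphic modification \cite{KW01}, \cite{KW16}, \cite{KW17}. But many different modules have the same modified supercharacter. In the last remark of \cite{KW17} Verlinde's formula is applied to a family of $\widehat D(2,1;a)$-modules, without reference to a tensor product. This leaves open whether mock modular characters determine the actual fusion rules.

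A Verlinde formula with a continuous spectrum was proposed in examples in \cite{CR13}, \cite{AC14}; limits like \eqref{0.2} were used for the same purpose in \cite{CM14}. Fusion rules have been established for $gl_{1|1}$ and for $s\ell_{2|1}$ at two levels \cite{CMY22}, for $osp_{1|2n}$ \cite{CGL24}, and in the semisimple categories at boundary admissible levels \cite{LW26}.

In this paper we settle the question for the category $\cC$, for all $\fg$ and $K$ as above. First, $\cC$ is a rigid braided tensor category (Theorem \ref{th3.3}). Hence its Grothendieck group $\cK$, in which change of parity acts as $-1$, is a ring.

Second, let $\cR$ be the ring of supercharacters of finite-dimensional $\fg$-modules. We construct a ring homomorphism
\begin{equation}\label{0.3}
\phi:\cR\to\cK,\qquad \sch\phi(E)=\sum_{\ga\in L^\#}t_\ga\big(\sch M(E)\big),
\end{equation}
where $M(E)$ is the Weyl module and $L^\#$ is the coroot lattice of $\fg^\#$. It is surjective, except for $osp_{2n+2|2n}$ and $D(2,1;a)$ with $\fg^\#$ of orthogonal type, where it becomes surjective after inverting $2$ (Theorem \ref{th4.3}). This is the analogue of the Kac--Walton rule.

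Third, we attach an explicit set $\cZ_T$ to each set $T$ of linearly independent, pairwise orthogonal isotropic roots. Let $\cZ=\bigcup_T\cZ_T$. Our main result, Theorem \ref{th5.3}, says that the kernel of $\phi$ is the ideal of $\cZ$, that the limit \eqref{0.2} exists for all $z\in\cZ$, and that the fusion multiplicities are the unique solution of \eqref{0.1}. The set $\cZ_\emptyset$ is the continuous spectrum expected from the examples. It is empty at small levels, so the other strata cannot be omitted. The modular data of modified supercharacters correspond to maximal $T$ (Remark \ref{rem5.5}).

The main step is in Section 4. Fusion with a Weyl module is easy to compute at the level of Euler characteristics, but its derived functors do not vanish in general. We show that they preserve $\cC$ and that, by rigidity, they commute with fusion in $\cC$.

The use of Lie algebra homology for fusion rules goes back to Teleman \cite{T95}, and our description of $\bt$ is that of Kazhdan and Lusztig \cite{KL93}. Associativity rests on \cite{H25} and \cite{CKM}. The proof of rigidity uses the counting argument of Etingof and Penneys \cite{EP24}, which McRae \cite{M26} has extended to non-semisimple categories of modules over vertex operator algebras. The formula for $\sch V$ in Section 2 is due to Gorelik and Kac \cite{GK15}. We prove these last two results in the form we need.

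We do not treat fractional admissible levels, complementary integrable modules with $h^\vee/K<0$ (such as those used for $N=3$ in \cite{KW17}), or modules with infinite-dimensional energy subspaces.

\section{Affine Lie superalgebras and their integrable modules}

We assume that $\fg$ is not a Lie algebra. Let $\fh$ be a Cartan subalgebra of dimension $\ell$, let $\Delta$ be the set of roots and $Q$ the root lattice, and put $p(\al)=\sdim\fg_\al$. We assume that the form $(\,.\,|\,.\,)$ is real on $Q$. One has
\begin{equation}\label{1.1}
\sum_{\al\in\Delta}p(\al)\al(z)^2=2h^\vee(z|z),\qquad z\in\fh.
\end{equation}
The possibilities with $h^\vee\ge0$ are:
\begin{center}
\begin{tabular}{c||c|c|c|c|c}
 &(A)&(B)&(C)&(F)&(G)\\ \hline\hline
$\fg$&$s\ell_{m|n}$, $m>n$, or&$osp_{m|2n}$,&$osp_{m|2n}$,&$F(4)$&$G(3)$\\
 &$ps\ell_{n|n}$, $m=n$&$m\ge2n+2$&$m\le2n+2$&&\\ \hline
$\fg^\#$&$s\ell_m$&$so_m$&$sp_{2n}$&$so_7$&$G_2$
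\end{tabular}
\end{center}
The superalgebra $D(2,1;a)$ has the root system of $osp_{4|2}$. We include it in (B) if $\fg^\#$ has two simple ideals, and in (C) otherwise. We use the customary coordinates $\eps_i,\delta_j$.

Let $\fh^\#$, $\Delta^\#$, $W^\#$, $L^\#$ be the Cartan subalgebra, roots, Weyl group and coroot lattice of $\fg^\#$. Write $\fh=\fh^\#\oplus\fh^\flat$ (orthogonal sum), and accordingly $\mu=\m u^\#+\mu^\flat$. In all cases \emph{the form is negative definite on $\fh^\flat_\RR$}. If $\theta$ is the highest root of a simple ideal of $\fg^\#$, then $|\al(\theta^\vee)|\le1$ for all roots $\al\ne\pm\theta$.

Fix $K>0$ such that the numbers $k_\theta=2K/(\theta|\theta)$ are integers. Put
\[
s=\frac K{K+h^\vee}\in(0,1],\qquad \ip ab=(K+h^\vee)(a|b)\quad(a,b\in\fh).
\]
We identify $\fh$ with $\fh^*$ \emph{by means of $\ip{\,.\,}{\,.\,}$}. Let $q=e^{2\pi i\tau}$ and $e^\mu=e^{2\pi i\ip\mu z}$. Positive systems are defined by generic elements of $\fh_\RR$. We fix one, $\Delta_+$, with Weyl vector $\rho$, and put
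\[
R=\prod_{\al\in\Delta_+}(e^{\al/2}-e^{-\al/2})^{p(\al)},\quad
P=\prod_{j\ge1}\Big((1-q^j)^\ell\prod_{\al\in\Delta}(1-q^je^\al)^{p(\al)}\Big),\quad
\wR=q^{\ip\rho\rho/2}RP.
\]
For $\nu\in\fh$ define
\[
(t_\nu f)(\tau,z)=e^{s\nu}q^{s\ip\nu\nu/2}f(\tau,z+\tau\nu),\qquad
(\hat t_\nu f)(\tau,z)=e^{\nu}q^{\ip\nu\nu/2}f(\tau,z+\tau\nu).
\]
By \eqref{1.1} and the quasi-periodicity of the Jacobi theta function,
\begin{equation}\label{1.2}
\wR\,t_\ga f=(-1)^{2\rho(\ga)}\,\hat t_\ga(\wR f),\qquad\ga\in L^\#.
\end{equation}

All $\wg$-modules are of level $K$, and all morphisms are even. A module is \emph{ordinary} if it is the direct sum of finite-dimensional generalized eigenspaces of the Sugawara operator $L_0$, with eigenvalues (called \emph{energies}) in a finite union of sets $h+\ZZ_{\ge0}$. Weights are understood in the generalized sense, and $\sch X$ is the supertrace of $q^{L_0}e^{2\pi iz}$ on $X$. For a finite-dimensional $\fg$-module $E$, the Weyl module $M(E)$ is induced from $E$, with $t\fg[t]$ acting as zero. If $E$ is irreducible with highest weight $\la$, then $M(E)$ has a unique irreducible quotient $L(E)$, and
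\[
\sch M(E)=q^{h_E}\,\sch E/P,\qquad h_E=\tfrac12\ip\la{\la+2\rho}.
\]
We write $V^K=M(\CC)$ and $V=L(\CC)$. The supercharacters of the modules $L(E)$, taken up to parity, are linearly independent.

Let $\fn=t^{-1}\fg[t^{-1}]$ and $\wn=\fn\oplus\fn_-$, where $\fn_-\subset\fg$ is spanned by the negative root vectors. The usual argument with the Casimir operator \cite{GL76} gives two facts about an ordinary module $X$. An irreducible $\fg$-module $E$ occurs in $H_*(\fn,X)$ only in energy $h_E$. A weight $\mu$ occurs in $H_*(\wn,X)$ only in energy $\frac12\ip\mu{\mu+2\rho}$. Hence $H_*(\wn,X)_\mu$ is finite-dimensional, and, expanding $R$ in the $e^{-\al}$, $\al\in\Delta_+$, we get
\begin{equation}\label{1.3}
\wR\sch X=\sum_\mu a_X(\mu)\,e^\mu q^{\ip\mu\mu/2},\qquad a_X(\mu+\rho)=\sum_j(-1)^j\sdim H_j(\wn,X)_\mu .
\end{equation}

Call a weight $\mu$ \emph{restricted} if $\mu^\#/s$ lies in
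\[
A=\{x\in\fh^\#_\RR:\ |\al(x)|\le1\ \text{for all }\al\in\Delta^\#\}.
\]
This means that $\mu(w\theta^\vee)\le k_\theta$ for all $\theta$ and all $w\in W^\#$. A $\fg$-module is restricted if all its weights are. The set $A$ is the Voronoi cell of $L^\#$:
\begin{equation}\label{1.4}
\ip{x+\ga}{x+\ga}\ge\ip xx\qquad(x\in A,\ \ga\in L^\#).
\end{equation}
If a series in $q$ is invariant under the level $K$ action of the affine Weyl group $\widehat W^\#$, then all weights in its lowest coefficient are restricted, since otherwise an affine reflection would lower the energy. In particular, $E$ is restricted if $L(E)$ is integrable.

\begin{lemma}\label{lem1.1}
Fix a coset of $Q$ in $\fh^*$ and $C>0$. Consider the irreducible finite-dimensional $\fg$-modules $E$ whose weights $\mu$ lie in this coset and satisfy $\ip{\mu^\#}{\mu^\#}\le C$. For each real $c$, only finitely many of them have $\operatorname{Re}h_E\ge c$. In particular, $\operatorname{Re}h_E$ is bounded above.
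\end{lemma}
\begin{proof}
The imaginary part of the highest weight $\la$ is fixed, $\la^\#$ is bounded, and the form is negative definite on $\fh^\flat_\RR$.
\end{proof}

\begin{lemma}\label{lem1.2}
Each $X\in\cC$ has finite length, and all $H_j(\fn,X)$ are finite-dimensional.
\end{lemma}
\begin{proof}
The weights of $X$ lie in finitely many cosets of $Q$. By Lemma \ref{lem1.1}, only finitely many $L(E)$ can be subquotients of $X$, and each occurs finitely often.

Let $\fn^\#=t^{-1}\fg^\#[t^{-1}]$. Use the Hochschild--Serre spectral sequence of this subalgebra, and filter $\fn/\fn^\#$ by energy. We see that each $\fh^\#$-weight of $H_j(\fn,X)$ is a weight of $H_i(\fn^\#,X)\otimes\Lambda^{j-i}(\fn/\fn^\#)$ for some $i\le j$. Over $\wg^\#$, the module $X$ is a direct sum of copies of finitely many irreducible integrable modules. So these weights are bounded for fixed $j$, by \cite{GL76}. Now apply Lemma \ref{lem1.1} to the composition factors of $H_j(\fn,X)$. Each of them occurs in a single energy, hence finitely often.
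\end{proof}

Thus $\cC$ is an abelian category, closed under taking the contragredient module $X'$.

\section{The series $\Theta_E$ and the vacuum supercharacter}

For $E\in\cR$ put
\begin{equation}\label{2.1}
\Theta_E=\sum_{\ga\in L^\#}t_\ga\big(\sch M(E)\big).
\end{equation}
Each term is expanded in powers of $q$, with rational functions of the $e^\mu$ as coefficients. The order in $q$ of $1/P(\tau,z+\tau\ga)$ is
\[
D(\ga)=\sum_{\al(\ga)>0}p(\al)\binom{\al(\ga)}2 .
\]
We refer to (B) with $m=2n+2$ as the \emph{exceptional case}. In this case $s=1$, and we define $\ga_0\in L^\#$ by $\eps_i(\ga_0)=2\delta_{i1}$.

\begin{lemma}\label{lem2.1}
Let $0\ne\ga\in L^\#$. Then $D(\ga)\ge0$. Equality holds only in the exceptional case, for $\ga\in\ZZ\, w\ga_0$ with $w\in W^\#$.
\end{lemma}
\begin{proof}
Let $\ga_i\in\ZZ$ be the coordinates of $\ga$. Put $a=\sum(\ga_i^2-|\ga_i|)$, $b=\sum|\ga_i|$ and $d=\sum_{i<j}\min(|\ga_i|,|\ga_j|)$. Summing over the roots, we find
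\[
\text{(A) }2D\ge(m-n)a+b,\quad \text{(B) }2D=(m-2n-2)a+2d,\quad \text{(C) }2D=(2n+2-m)a+2b+2d .
\]
In (A) we used $\sum\ga_i=0$ and $\sum_{i<j}|\ga_i-\ga_j|\le(m-1)b$. In (B), if $d=0$, then $\ga$ has a single non-zero coordinate. It is even, so $a>0$.

In (F) we may assume $\ga_1\ge\ga_2\ge\ga_3\ge0$. The positive values on $\ga$ of the even roots add up to $5\ga_1+3\ga_2+\ga_3$, and those of the odd roots to at least $4\ga_1$. So $2D\ge3\sum\ga_i^2-\ga_1-3\ga_2-\ga_3>0$.

In (G) the short roots of $G_2$ take the values $\pm u,\pm v,\pm(u+v)$, where $u\ge v\ge0$ and $u\ge1$. Then
\[
D\ge\tbinom{2u+v}2+\tbinom{u+2v}2-\tbinom u2-\tbinom v2-\tbinom{u+v}2>0.\qedhere
\]
\end{proof}

For irreducible $E$, the term of \eqref{2.1} with index $\ga$ has order at least
\begin{equation}\label{2.2}
h_E+D(\ga)+\min_\mu\big(\tfrac s2\ip\ga\ga+\mu(\ga)\big),
\end{equation}
where $\mu$ runs over the weights of $E$. Hence the sum \eqref{2.1} converges $q$-adically.

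\begin{lemma}\label{lem2.2}
\begin{enumerate}
\item[(a)] The coefficients of $\Theta_E$ are finite sums of exponentials, and $\Theta_E$ is $\widehat W^\#$-invariant.
\item[(b)] One has $\wR\,\Theta_E=\sum_\mu b_E(\mu)e^\mu q^{\ip\mu\mu/2}$, where $b_E=\sch E*b_1$ (convolution).
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $\sch M(E)=G/P^\#$, where $P^\#$ is the analogue of $P$ for $\fg^\#$. The factors in the denominator of $G$ do not depend on $z^\#$, so $t_\ga$ may be applied to the expansion of $G$ term by term. Expand $G$ in characters $\chi$ of irreducible $\fg^\#$-modules; the bound \eqref{2.2} holds for each term. By the Weyl--Kac formula, $\sum_\ga t_\ga(\chi/P^\#)$ is zero or, up to a sign and a power of $q$, the character of an integrable $\wg^\#$-module.

(b) Expand $\wR\sch M(E)$ with respect to an arbitrary positive system. By \eqref{1.3} it has the form $\sum a(\mu)e^\mu q^{\ip\mu\mu/2}$, where $\sum a(\mu)e^\mu$ is the expansion of $R\sch E$. The operator $\hat t_\ga$ replaces $a(\mu)$ by $a(\mu-\ga)$. For a suitable positive system, which depends on $\ga$ but not on $E$, the result is the $q$-adic expansion of $\hat t_\ga(\wR\sch M(E))$. So, by \eqref{1.2}, the claim holds for each term of \eqref{2.1}.
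\end{proof}

In the exceptional case, call an irreducible restricted module \emph{special} if it has a weight $\mu$ with $\mu(\ga_0)=\frac12\ip{\ga_0}{\ga_0}$. This is the largest value allowed by \eqref{1.4}.

\begin{lemma}\label{lem2.3}
Let $E$ be irreducible and restricted. Then $\Theta_E=q^{h_E}(f+O(q))$, and $f=\sch E$ unless $E$ is special. Up to parity there is at most one special module. It has the weight $\ga_0/2$ with multiplicity one, and the coefficient of $e^{\ga_0/2}$ in $f$ is twice that in $\sch E$.
\end{lemma}
\begin{proof}
The minimum in \eqref{2.2} is non-negative by \eqref{1.4}. By Lemma \ref{lem2.1}, a term with $\ga\ne0$ contributes to $f$ only if $E$ is special and $\ga\in W^\#\ga_0$.

Let $E$ be special. For each $i>1$ we have $\ga_0=(\eps_1+\eps_i)^\vee+(\eps_1-\eps_i)^\vee$. Hence a restricted weight with $\mu(\ga_0)=\frac12\ip{\ga_0}{\ga_0}$ has $\mu^\#=\ga_0/2$. Therefore the top eigenspace of $\ga_0$ in $E$ is killed by all odd root vectors commuting with $\ga_0$, and so by $sp_{2n}$. This eigenspace is irreducible over the centralizer of $\ga_0$. So it is one-dimensional of weight $\ga_0/2$, and it determines $E$.

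Let $\ga\in W^\#\ga_0$. The roots with $\al(\ga)>0$ have $\al(\ga)=2$, and satisfy $\sum p(\al)=0$ and $\sum p(\al)\al=0$. So $\ga$ contributes to $f$ the function
\[
\pm e^{\ga/2}\prod_{\al(\ga)=2}(1-e^{-\al})^{-p(\al)},
\]
where the sign is the parity of the weight $\ga_0/2$. Give $e^\mu$ the degree $\mu(\ga_0)$. For $\ga=\ga_0$, the top degree part of this function is $\pm e^{\ga_0/2}$. For $\ga\ne\ga_0$, its degree is at most $\frac12\ip\ga{\ga_0}<\frac12\ip{\ga_0}{\ga_0}$. Indeed, for $\ga=-\ga_0$ the degrees of the factors cancel, and otherwise the odd factors have degree $0$.
\end{proof}

Call a positive system \emph{good} if its simple roots and its highest root $\theta_\fg$ have non-negative square length. Its \emph{alcove} is the set of $x\in\fh_\RR$ on which all positive roots take values in $[0,1]$. For $ps\ell_{n|n}$, until the end of this section we use the finer grading by the root lattice of $gl_{n|n}$, and the positive systems of $gl_{n|n}$. Both $V^K$ and $\Theta_1$ carry this grading, and \eqref{1.3} and Lemma \ref{lem2.2} remain valid for it.

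\begin{lemma}\label{lem2.4}
The set $A$ lies in the convex hull of the alcoves of the good systems.
\end{lemma}
\begin{proof}
We may assume that $x\in A$ is dominant and generic. Extend it to $x'=x+x^\flat$ as follows:
\begin{itemize}
\item[(A)] $\delta_j(x')=\eps_j(x)$ for all $j$, or $\delta_j(x')=\eps_{m-n+j}(x)$ for all $j$;
\item[(B)] $\delta_j(x')=|\eps_{j+1}(x)|$;
\item[(C)] $\eps_j(x')=\delta_j(x)$ for $j\le n$, and $\eps_{n+1}(x')=0$ if $m=2n+2$;
\item[(F)] $\delta(x')=(\eps_1+\eps_2-\eps_3)(x)$, the odd roots being $\frac12(\pm\eps_1\pm\eps_2\pm\eps_3\pm\delta)$;
\item[(G)] $\delta(x')$ is the middle one of the three numbers $|\eps_i(x)|$.
\end{itemize}
Then $x'$ lies in the alcove of a good system. In (A)--(C) take the order $\eps_1>\delta_1>\eps_2>\delta_2>\cdots$; for the second choice in (A) take $\cdots>\eps_{m-1}>\delta_n>\eps_m$. In (F) and (G) take the system obtained by slightly decreasing $\delta(x')$.

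Except in (A), changing the sign of $x^\flat$ gives another such point, and $x$ is the average of the two. In (A), where we use diagonal matrices modulo scalars, average over the permutations of the $\delta_j$. The common value of the $\delta_j$ is then $\ge0$ for the first choice and $\le0$ for the second. So $x$ is a convex combination of the two averages.
\end{proof}

\begin{proposition}[cf.\ \cite{GK15}, \cite{GS18}]\label{prop2.5}
One has $\sch V=\Theta_1$. An ordinary module is integrable if and only if it is a module over the vertex algebra $V$.
\end{proposition}
\begin{proof}
We first show that no monomial $q^je^\la$ with $j>0$ and $\la\in Q$ has all of the following properties:
\begin{enumerate}
\item[(i)] $\la$ is restricted;
\item[(ii)] for every good system, $j\theta_\fg-\la$ is a non-negative combination of simple roots;
\item[(iii)] $\ip\la{\la+2\rho}=2j$ for the Weyl vector $\rho$ of some good system.
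\end{enumerate}
By (ii) and Lemma \ref{lem2.4}, $\la(x)\le j$ for all $x\in A$. Taking $x=\la^\#/s$ gives $\ip\la\la\le\ip{\la^\#}{\la^\#}\le sj$. For a good system, $\ip\rho\al\ge0$ for all simple $\al$, and $\ip{\theta_\fg}{\theta_\fg+2\rho}=2(1-s)$. So (ii) also gives $\ip\la\rho\le(1-s)j$. Now (iii) implies $2j\le(2-s)j$, which is false.

The vectors $e_\theta(-1)^{k_\theta+1}|0\rangle$ are killed by $t\fg[t]$, because $\al(\theta^\vee)\ge-1$ for $\al\ne-\theta$. Let $\widetilde V\ne0$ be the quotient of $V^K$ by the submodule they generate. The ordinary $\widetilde V$-modules are those on which the fields $e_\theta(z)^{k_\theta+1}$ vanish, that is, the integrable ones. If $\widetilde V$ had a non-zero proper submodule, a highest weight vector of lowest energy in it would satisfy (i)--(iii). So $\widetilde V=V$.

Next, all monomials of $\Theta_1$ satisfy (ii). To see this, fix a good system and let $\widehat\rho$ be the affine Weyl vector. By \eqref{1.2} and the Weyl denominator formula for $\fg^\#$, the numerator of $\Theta_1$ is
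\[
\sum_{w\in\widehat W^\#}\pm\, e^{w(K\Lambda_0+\widehat\rho)}\prod_{\al\in\Delta_+\setminus\Delta^\#}(1-e^{-w\al})^{p(\al)} .
\]
The even roots in this product are fixed by $w$. The odd factors expand in exponentials of negative affine roots, whatever the sign of $w\al$. Since the system is good, $K\Lambda_0+\widehat\rho$ is dominant for $\wg^\#$, so $w(K\Lambda_0+\widehat\rho)\le K\Lambda_0+\widehat\rho$. This proves (ii).

Suppose that $\Theta_1-\sch V=q^jf+\cdots$ with $f\ne0$. Then $j>0$ by Lemma \ref{lem2.3}. Let $\la$ be a maximal weight of $f$ for some good system. It satisfies (ii) as just shown, (i) by Lemma \ref{lem2.2}(a), and (iii) by \eqref{1.3} and Lemma \ref{lem2.2}(b). This is a contradiction.
\end{proof}

\section{The tensor category of integrable modules}

Let $\cA$ be the category of all finitely generated ordinary $\wg$-modules. Let $\cW\subset\cA$ consist of the modules which are free over $U(\fn)$; equivalently, which have a finite filtration by Weyl modules. Inducing a finite-dimensional generating $\fg[t]$-submodule, we see that each object of $\cA$ is a quotient of an object of $\cW$.

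A module $X$ over a vertex operator algebra $U$ is \emph{$C_1$-cofinite} if the span of the vectors $u_{(-1)}x$, with $u\in U$ of positive weight and $x\in X$, has finite codimension. Huang \cite{H25} proved that the $C_1$-cofinite grading-restricted generalized $U$-modules form a braided monoidal category, in which $X\bt Y$ is the universal target of an intertwining operator from $X$ and $Y$. By the main theorem of \cite{CKM}, if a vertex operator superalgebra extends $U$ and lies in this category, then the same holds for those of its modules which lie in this category. (The category is assumed abelian in \cite{CKM}, but, as noted in the introduction there, only cokernels are needed; see also \cite{MN25}.) We apply this to the even part $U$ of $V^K$. The following lemma is similar to results on cyclic orbifolds \cite{Mi15}.

\begin{lemma}\label{lem3.1}
Each object of $\cA$ is $C_1$-cofinite over $U$.
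\end{lemma}
\begin{proof}
It suffices to consider $M(E)$. Let $C$ be the span above. It contains $a(-i)M(E)$ for even $a\in\fg$ and $i\ge1$. For odd $a,b$ and $i,j\ge1$, the vector $(a(-i)b(-j)|0\rangle)_{(-1)}x$ equals $a(-i)b(-j)x$ up to terms of lower PBW degree. Hence $M(E)/C$ is spanned by $E$ and the vectors $c(-N)e$, with $c$ odd and $e\in E$.

Let $f$ be a linear form on the degree $N$ part of $M(E)$ which vanishes on $C$. Choose odd $a,b$ with $(a|b)\ne0$. Then
\[
f\big(a(z_1)b(z_2)c(z_3)e\big)=\frac{F(z_1,z_2,z_3)}{z_1z_2z_3\prod_{i<j}(z_i-z_j)^2},
\]
where $F$ is a homogeneous polynomial of degree $N+6$. The coefficients of the expansion of the left side in $z_1-z_2$ have the form $f(Y(u,z_2)c(z_3)e)$ with $u\in U$. They are bounded as $z_2\to\infty$, because $f(C)=0$. So $F$ has degree at most $6$ along the vector $(1,1,0)$, and likewise along $(1,0,1)$ and $(0,1,1)$. These vectors form a basis, so $F=0$ if $N>12$. The double pole at $z_1=z_2$ then gives $K(a|b)f(c(-N)e)=0$.
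\end{proof}

Thus $(\cA,\bt,V^K)$ is a braided monoidal category, and $\bt$ preserves cokernels.

We recall the description of $\bt$ from \cite{KL93} (cf.\ \cite{Z08}), which requires only $K+h^\vee\ne0$. Attach $X$ to $t=1$ and $Y$ to $t=0$. Let $\fl$ be the Lie superalgebra of $\fg$-valued rational functions which have poles only at $0$ and $1$ and vanish at $\infty$. It acts on $X\otimes Y$. Let $\fm_\fl\subset U(\fl)$ and $\fm\subset U(\fn)$ be the augmentation ideals. Since $\fg=[\fg,\fg]$, expansion at $\infty$ identifies $U(\fl)/\fm_\fl^j$ with the finite-dimensional algebra $U(\fn)/\fm^j$. Then, naturally in $X$ and $Y$,
\begin{equation}\label{3.1}
(X\bt Y)/\fm^j(X\bt Y)\simeq(X\otimes Y)/\fm_\fl^j(X\otimes Y).
\end{equation}
Indeed, the right sides are finite-dimensional, and $\wg$ acts on their inverse limit. The $L_0$-finite vectors of this limit form an object of $\cA$. It has the required universal property, because an intertwining operator, evaluated at $1$, is the same as a map from $X\otimes Y$ to the completed target which commutes with all $\fg$-valued functions regular outside $0,1,\infty$.

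For a $\fg$-module $E$, let $E(1)$ be the evaluation module at $t=1$.

\begin{lemma}\label{lem3.2}
\begin{enumerate}
\item[(a)] The category $\cW$ is closed under $\bt$, and ranks multiply. Fusion with an object of $\cW$ preserves short exact sequences in $\cW$.
\item[(b)] For $Y\in\cW$, the module $E(1)\otimes Y$ is free over $U(\fn)$, and there is a natural isomorphism of $\fg$-modules $H_0(\fn,M(E)\bt Y)\simeq H_0(\fn,E(1)\otimes Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By partial fractions and the PBW theorem, the tensor product of two Weyl modules is free over $U(\fl)$. Hence $X\otimes Y$ is free for $X,Y\in\cW$, and its rank is the product of their ranks. Exact sequences of free modules split, so (a) follows from \eqref{3.1}. In (b), freeness is the tensor identity. The isomorphism follows from \eqref{3.1} and from $M(E)\otimes Y=U(\fl)\otimes_{U(\fn)}(E(1)\otimes Y)$.
\end{proof}

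If $X\in\cC$ and $Y\in\cA$, then the maximal ideal of $V^K$ kills $X\bt Y$, by the Jacobi identity for intertwining operators. So $X\bt Y\in\cC$ by Proposition \ref{prop2.5}. The surjection $X=V^K\bt X\to V\bt X$ has a left inverse, given by the action of $V$ on $X$. Hence $\cC$ is a braided monoidal category with unit $V$.

Since $V\simeq V'$, the symmetries of intertwining operators \cite{FHL93} give a natural isomorphism $\Hom(X\bt Y,V)\simeq\Hom(X,Y')$ on $\cC$. Thus a pairing $e:X\bt Y\to V$ has a left radical in $X$ and a right radical in $Y$, and the quotients by them are contragredient to each other. If both radicals vanish, we call $e$ non-degenerate. Then $f\mapsto e(f\bt1)$ is a bijection $\Hom(Z,X)\to\Hom(Z\bt Y,V)$, and similarly in the second argument.

\begin{theorem}\label{th3.3}
The category $\cC$ is rigid. In particular, $\bt$ is exact on $\cC$.
\end{theorem}
\begin{proof}
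We adapt \cite{EP24}; cf.\ \cite{M26}. Denote the braiding by $c$. Let $X\in\cC$ and $Y=X'$, and let $e:X\bt Y\to V$ be non-degenerate. Then so is $e'=e\,c_{X,Y}^{-1}:Y\bt X\to V$. Put
\[
J=X\bt Y,\qquad l=1\bt e':J\bt X\to X,\qquad r=e'\bt1:Y\bt J\to Y .
\]
Let $J_1,J_2\subset J$ be the left and right radicals of the pairing $B=e(l\bt1)=e(1\bt r)$ on $J\bt J$. Then $l$ vanishes on $J_1\bt X$, and $r$ vanishes on $Y\bt J_2$.

We claim that $e(J_1)=0$. Suppose not; then $e:J_1\to V$ is onto. Let $\sigma_i$ be the generators of the braid group $B_n$, acting on $X^{\bt n}$, and let $b_i=\sigma_{n-1}\cdots\sigma_i$, $b_n=1$. Since $b_i\sigma_k=\sigma_{k-1}b_i$ for $k>i$, we have
\begin{equation}\label{3.2}
b_ib_j^{-1}\in B_{n-1}\sigma_{n-1}B_{n-1}\qquad(i<j).
\end{equation}
Let $Z=Y^{\bt(n-1)}$, and let $f_1,\dots,f_n:Z\bt X^{\bt(n-1)}\to V$ be not all zero. We show that
\begin{equation}\label{3.3}
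\sum_i(f_i\bt e)(1_Z\bt b_i\bt1_Y)\ne0\quad\text{in }\Hom(Z\bt X^{\bt n}\bt Y,V).
\end{equation}
Let $j$ be the largest index with $f_j\ne0$. Compose the sum with $1\bt b_j^{-1}\bt1$ and restrict it to $Z\bt X^{\bt(n-1)}\bt J_1$. By \eqref{3.2}, each term with $i<j$ contains the morphism $(1\bt e)(c_{X,X}\bt1)=l\,c_{X,J}$, which vanishes on $X\bt J_1$. The term with $i=j$ is $f_j\bt e|_{J_1}\ne0$. This proves \eqref{3.3}.

By induction, $\dim\Hom(Y^{\bt n}\bt X^{\bt n},V)\ge n!$. On the other hand, a morphism to the irreducible module $V$ is determined by its effect on $H_0(\fn,\,.\,)$. By Lemma \ref{lem3.2}(a), this dimension therefore grows at most exponentially in $n$. The contradiction proves the claim.

So $e$ factors through $J/J_1$, which $B$ pairs non-degenerately with $J/J_2$. Hence there is $u:V\to J/J_2$ with $B(1\bt u)=e$. Let $\bar r:Y\bt(J/J_2)\to Y$ be induced by $r$. Since $e$ is non-degenerate, $\bar r(1_Y\bt u)=1_Y$. Therefore $(1_X\bt\bar r)(1_J\bt u)=1_J$.

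But $1_X\bt r=l\bt1_Y$ vanishes on $J_1\bt J$, so $1_X\bt\bar r$ vanishes on $J_1\bt(J/J_2)$. Thus $J_1=0$, and comparing lengths gives $J_2=0$. Now $u:V\to X\bt Y$ satisfies $r(1\bt u)=1_Y$. Finally,
\[
e'\big(1_Y\bt l(u\bt1_X)\big)=e'\big(r(1_Y\bt u)\bt1_X\big)=e',
\]
so $l(u\bt1)=1_X$. Thus $e'$ and $u$ are an evaluation and a coevaluation.
\end{proof}

Let $\cK$ be the Grothendieck ring of $\cC$ modulo the relations $[\Pi X]=-[X]$, where $\Pi$ changes parity. For irreducible $X,Y$ we have
\[
[X][Y]=\sum_ZN_{XY}^Z[Z],\qquad N_{XY}^Z=[X\bt Y:Z]-[X\bt Y:\Pi Z],
\]
where $Z$ runs over the irreducible modules up to parity. Unless $\fg=ps\ell_{n|n}$ with $n$ odd, parity is a homomorphism $Q\to\ZZ/2\ZZ$. Then the weights dictate which one of $Z$, $\Pi Z$ can occur, and no information is lost.

\section{Fusion with Weyl modules}

The category $\cW$ is closed under extensions and under kernels of surjections. A surjection from an ordinary module onto an object of $\cW$ remains surjective after composition with a suitable morphism from an object of $\cW$. Let $\cD$ be the derived category of complexes in $\cW$ with homological degrees bounded below. By \cite[Theorem 12.1]{Ke96}, it is a full triangulated subcategory of the derived category of all ordinary modules.

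The category $\cD$ contains $\cC$. Indeed, if all $H_j(\fn,X)$ are finite-dimensional, then $X$ is a quotient of an object of $\cW$, and the kernel has the same property; now use Lemma \ref{lem1.2}.

By Lemma \ref{lem3.2}(a), $\bt$ induces a monoidal structure $\btl$ on $\cD$. An object of $\cD$ with homology in degrees $\ge i$ is represented by a complex in $\cW$ placed in degrees $\ge i$. Hence, if $G$ and $G'$ have homology in degrees $\ge0$ and $\ge i$ respectively, then $G\btl G'$ has homology in degrees $\ge i$, and
\begin{equation}\label{4.1}
H_i(G\btl G')=H_0(G)\bt H_i(G').
\end{equation}
In particular, for $X,Y\in\cC$ there is a unique morphism $\pi:X\btl Y\to X\bt Y$ which induces the identity on $H_0$. By uniqueness, it is natural and associative.

Fix a finite-dimensional $\fg$-module $E$, and put
\[
F_i(X)=H_i\big(X\btl M(E)\big),\qquad X\in\cC .
\]

\begin{lemma}\label{lem4.1}
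For all $i$ and all $X\in\cC$ we have $F_i(X)\in\cC$ and $F_i(X)\simeq X\bt F_i(V)$.
\end{lemma}
\begin{proof}
We use induction on $i$. Let $G(Y)=\tau_{\ge i}(Y\btl M(E))$ be the truncation. The lower homology lies in $\cC\subset\cD$, so $G(Y)\in\cD$. Hence $F_i(Y)=H_i(G(Y))\in\cA$.

Consider the composition
\[
X\btl G(Y)\longrightarrow X\btl Y\btl M(E)\xrightarrow{\ \pi\bt1\ }(X\bt Y)\btl M(E).
\]
Its source has homology in degrees $\ge i$. So it lifts uniquely to a morphism $X\btl G(Y)\to G(X\bt Y)$. By uniqueness, these lifts are natural, and the two resulting morphisms $X\btl Y\btl G(Z)\to G(X\bt Y\bt Z)$ coincide. Applying $H_i$ and \eqref{4.1}, we obtain natural and associative maps
\[
\psi_{X,Y}:X\bt F_i(Y)\to F_i(X\bt Y).
\]

Again by uniqueness, the composition of $\psi_{V,Y}$ with the surjection $F_i(Y)=V^K\bt F_i(Y)\to V\bt F_i(Y)$ is the identity. Hence $F_i(Y)\simeq V\bt F_i(Y)$ lies in $\cC$, and $\psi_{V,Y}$ is the unit isomorphism.

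Now use Theorem \ref{th3.3}. Coevaluation, $\psi$ and evaluation give a morphism
\[
F_i(X\bt Y)\to X\bt X'\bt F_i(X\bt Y)\to X\bt F_i(X'\bt X\bt Y)\to X\bt F_i(Y).
\]
It is inverse to $\psi_{X,Y}$, by the naturality and associativity of $\psi$ and the two rigidity identities. Take $Y=V$.
\end{proof}

\begin{lemma}\label{lem4.2}
One has $F_i=0$ for large $i$, and $\sum_i(-1)^ia_{F_i(X)}=\sch E*a_X$ for all $X\in\cC$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem3.2}(b) to a resolution of $X$. This gives spectral sequences of $\fg$-modules and of $\fh$-modules respectively:
\begin{equation}\label{4.2}
H_j(\fn,F_i(X))\Rightarrow H_{i+j}(\fn,E(1)\otimes X),\qquad
H_j(\wn,F_i(X))\Rightarrow H_{i+j}(\wn,E(1)\otimes X).
\end{equation}
Filter the standard complexes of $E(1)\otimes X$ by the energy of $\Lambda\fn\otimes X$. This filtration is increasing, bounded below and exhaustive. In the associated graded complex, $\fn$ acts trivially on $E$. Hence each composition factor of $H_i(\fn,E(1)\otimes X)$ is one of $E\otimes H_i(\fn,X)$.

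Suppose that $F_i(V)\ne0$, and let $e_i$ be the smallest real part of its energies. Let $E_1$ be an irreducible $\fg$-subquotient of a corresponding energy subspace. It is restricted and occurs in $H_0(\fn,F_i(V))$. By \eqref{4.2}, there are two possibilities.
\begin{itemize}
\item $E_1$ occurs in $H_j(\fn,F_{i-j+1}(V))$ for some $j\ge2$. Then $e_i\ge e_{i-j+1}+j$.
\item $E_1$ occurs in $E\otimes E_2$, where $E_2$ is a composition factor of $H_i(\fn,V)$. Then $h_{E_2}\ge i$.
\end{itemize}
The $\fg_{\bar0}$-highest weights of an irreducible $\fg$-module differ by sums of distinct odd roots. So in the second case the $\fh^\#$-weights of $E_2$ are bounded in terms of $E$ and $K$ only. By Lemma \ref{lem1.1}, this case occurs for only finitely many $i$. It follows that $e_i-i$ is bounded below. But $e_i$ is bounded above, by Lemma \ref{lem1.1}. Hence $F_i(V)=0$ for large $i$, and then $F_i=0$ by Lemma \ref{lem4.1}.

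Fix a weight $\mu$. The $\mu$-part of the second spectral sequence in \eqref{4.2} is now finite-dimensional. So $\sum_i(-1)^ia_{F_i(X)}(\mu+\rho)$ is the Euler characteristic of $H_*(\wn,E(1)\otimes X)_\mu$. Refine the energy filtration by the filtration of $E$ by weights. The homology of the associated graded complex is $\bigoplus_\nu E_\nu\otimes H_*(\wn,X)_{\mu-\nu}$. It is finite-dimensional, and its Euler characteristic is $(\sch E*a_X)(\mu+\rho)$.
\end{proof}

Define $\phi(E)=\sum_i(-1)^i[F_i(V)]\in\cK$.

\begin{theorem}\label{th4.3}
\begin{enumerate}
\item[(a)] The map $\phi$ is a ring homomorphism $\cR\to\cK$, and $\sch\phi(E)=\Theta_E$.
\item[(b)] The elements $\phi(E)$, where $E$ runs over the irreducible restricted $\fg$-modules up to parity, form a basis of $\cK$. In the exceptional case this holds after tensoring with $\ZZ[\frac12]$.
\end{enumerate}
\end{theorem}
\begin{proof}
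(a) By Lemmas \ref{lem4.1} and \ref{lem4.2},
\begin{equation}\label{4.3}
a_{\phi(E)x}=\sch E*a_x\qquad(x\in\cK).
\end{equation}
The map $x\mapsto a_x$ is injective by \eqref{1.3}. Taking $x=[V]$, we see that $\phi(E)$ depends only on $\sch E$, and additively. Taking $x=\phi(E_1)$, we see that $\phi$ is multiplicative. Finally, $a_V=b_1$ by Proposition \ref{prop2.5}, so $a_{\phi(E)}=b_E$ by Lemma \ref{lem2.2}(b).

(b) Let $E$ be irreducible, restricted and not special. By (a) and Lemma \ref{lem2.3}, $\phi(E)$ equals $[L(E)]$ plus a combination of classes $[L(E_1)]$ with $h_{E_1}-h_E\in\ZZ_{>0}$. If $E$ is special, the first term is $2[L(E)]$, and non-special $E_1$ with $h_{E_1}=h_E$ may also occur. All $E_1$ are restricted, and their weights lie in the same coset of $Q$ as those of $E$. By Lemma \ref{lem1.1}, this triangular system can be solved for $[L(E)]$ in finitely many steps.
\end{proof}

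For $X\in\cC$ we choose $\chi_X\in\cR\otimes\QQ$ with $\phi(\chi_X)=[X]$.

\section{The Verlinde formula}

Let $T$ be an \emph{isotropic set}, that is, a set (possibly empty) of linearly independent, pairwise orthogonal isotropic roots. Put
\[
\fh_T=\{z\in\fh:\ T(z)=0\},\qquad L_T=L^\#\cap\fh_T,\qquad \Delta_T=\{\al\in\Delta:\ \al\perp T,\ \al\notin\CC T\}.
\]
We need the following properties of the Duflo--Serganova functor attached to $T$ \cite{DS05}, \cite{GHSS22}. It sends $\fg$ to a Lie superalgebra $\fg_T$, with even Cartan subalgebra $\fh_T/\CC T$ and roots $\Delta_T$. It sends a $\fg$-module $E$ to a $\fg_T$-module with supercharacter $\sch E|_{\fh_T}$, and it preserves the eigenvalue of the Casimir operator. The isotropic roots of $\fg_T$ have multiplicity one, except that for $\fg_T=ps\ell_{2|2}$ they have multiplicity two.

The lattice $L_T$ is positive definite, of rank at least $\dim\fh^\#-|T|$. This number is the positive index of the form on $\fh_T/\CC T$. Hence the real orthogonal complement of $L_T$ in $\fh_T/\CC T$ is negative definite. No isotropic root of $\Delta_T$ vanishes on this complement, since such a root cannot lie in the span of $L_T$.

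Define $\rho_T$ and $R_T$ as in Section 1, with $\Delta_T$ in place of $\Delta$, and put $\wR_T=q^{\ip{\rho_T}{\rho_T}/2}R_T\,P|_{\fh_T}$. Write $R_T=A_T/D_T$, where $D_T$ is the product over the isotropic roots. Then $A_T$ is a finite sum of exponentials. Define
\begin{equation}\label{5.1}
\begin{aligned}
\overline\cZ_T&=\{z\in\fh_T\cap\fh_\RR:\ \ip{z-\rho_T}\ga\in\ZZ\ \text{for all }\ga\in L_T\},\\
\cZ_T&=\{z\in\overline\cZ_T:\ A_T(z)D_T(z)\ne0\},\qquad\cZ=\bigcup_T\cZ_T .
\end{aligned}
\end{equation}

Let $N_{T,E}=\wR_T\,\Theta_E|_{\fh_T}$, and let $\vartheta_T(y)=\sum_{\ga\in L_T}e^{-\pi y\ip\ga\ga}$. By Theorem \ref{th4.3}, $\Theta_E$ is a combination of supercharacters of quotients of Weyl modules. So it converges when $|\operatorname{Im}\al(z)|<\operatorname{Im}\tau$ for all roots $\al$.

\begin{lemma}\label{lem5.1}
\begin{enumerate}
\item[(a)] For irreducible $E$,
\begin{equation}\label{5.2}
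N_{T,E}=\sum_{\ga\in L_T}(-1)^{2\rho_T(\ga)}\,\hat t_\ga\big(q^{h_E+\ip{\rho_T}{\rho_T}/2}R_T\sch E\big).
\end{equation}
This series converges to a meromorphic function for $\operatorname{Im}\tau>0$, $z\in\fh_T/\CC T$. It satisfies the heat equation, that is, the equation satisfied by all the functions $e^\mu q^{\ip\mu\mu/2}$.
\item[(b)] For $E\in\cR$ and $z\in\overline\cZ_T$ with $D_T(z)\ne0$,
\[
\lim_{y\downarrow0}N_{T,E}(iy,z)/\vartheta_T(y)=R_T(z)\sch E(z).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\ga\in L^\#$, and suppose that $\beta(\ga)\ne0$ for some $\beta\in T$. Then $1/P(\tau,z+\tau\ga)$ has a factor $1-e^{\pm\beta}$ in its numerator. No factor of its denominator vanishes identically on $\fh_T$, since even roots are not isotropic. So this term of \eqref{2.1} vanishes on $\fh_T$. To the remaining terms apply \eqref{1.2} for $\fg_T$.

The series converges because $L_T$ is positive definite. Each term satisfies the heat equation, since $\sch E|_{\fh_T}$ is the supercharacter of a $\fg_T$-module with the same Casimir eigenvalue as $E$.

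(b) We may assume that $E$ is irreducible. For $z\in\overline\cZ_T$, the signs in \eqref{5.2} cancel the factors $e^\ga$. Up to a factor which tends to $1$, we get
\[
\sum_{\ga\in L_T}e^{-\pi y\ip\ga\ga}\,(R_T\sch E)(z+iy\ga).
\]
Since $z$ is real, $|D_T(z+iy\ga)|\ge|D_T(z)|$. So the second factor is $O(e^{Cy|\ga|})$. Substitute $\ga=x/\sqrt y$ and apply dominated convergence.
\end{proof}

\begin{lemma}\label{lem5.2}
If $E\in\cR\otimes\QQ$ vanishes on $\cZ$, then $\Theta_E=0$.
\end{lemma}
\begin{proof}
We prove that $N=N_{T,E}$ is zero by descending induction on $|T|$. So we assume that $\Theta_E$ vanishes on $\fh_{T\cup\{\beta\}}$ for each isotropic $\beta\in\Delta_T$.

We first show that $N$ has no poles. By \eqref{5.2}, the possible poles are the hyperplanes $\beta(z)+\beta(\ga)\tau\in\ZZ$, with $\beta\in\Delta_T$ isotropic and $\ga\in L_T$. The function $N$ changes only by a sign under $\hat t_\ga$. The same is true under translation by an even coroot which lies in $\fh_T$. There is such a coroot on which $\beta$ equals $\pm1$. In (A) take $(\eps_i-\eps_j)^\vee$, where $\eps_i$ occurs in $\beta$ and $\eps_j$ occurs neither in $\beta$ nor in $T$. In (B) and (C) take a suitable $(2\delta_j)^\vee$. In (F) and (G) take the coroot of the ideal $s\ell_2$.

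So it suffices to consider the hyperplane $\beta(z)=0$. Near its real points, $N$ is the product of $\wR_T$ and a holomorphic function which vanishes on the hyperplane. This removes the pole, unless $\fg_T=ps\ell_{2|2}$. In that case a simple pole could remain along the isotropic line $\beta(z)=0$. By the heat equation, its residue is constant along this line. Since $N$ is even in $z$, the residue is odd. So it is zero.

Thus $N$ is entire in $z$. Its exponents lie in finitely many cosets of a lattice, so it has a Fourier expansion. By the heat equation and \eqref{5.2},
\[
N=\sum_\mu a(\mu)e^\mu q^{\ip\mu\mu/2},\qquad a(\mu+\ga)=(-1)^{2\rho_T(\ga)}a(\mu)\quad(\ga\in L_T).
\]
The real parts of the exponents of $q$ in $N$ are bounded below, and the orthogonal complement of $L_T$ is negative definite. Hence $a$ is supported on finitely many $L_T$-orbits. Let $f=\sum a(\mu)e^\mu$, where the sum is over representatives of these orbits.

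Let $z\in\overline\cZ_T$ and $D_T(z)\ne0$. The proof of Lemma \ref{lem5.1}(b) shows that $N(iy,z)/\vartheta_T(y)\to f(z)$. So $f(z)=R_T(z)\sch E(z)$. This is zero, because either $A_T(z)=0$ or $z\in\cZ_T$. Such points $z$ are dense in $\overline\cZ_T$. Exponentials from different $L_T$-orbits are linearly independent on $\overline\cZ_T$. Hence $f=0$ and $N=0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{th5.3}
Let $\fg$ and $K$ be as in Section 1, and let $\cZ$ be the set \eqref{5.1}.
\begin{enumerate}
\item[(a)] The kernel of $\phi$ is the ideal $I$ of all supercharacters which vanish on $\cZ$. Thus $\cK\simeq\cR/I$; in the exceptional case this holds after inverting $2$.
\item[(b)] For $X\in\cC$ and $z\in\cZ$, the limit
\[
d_z(X)=\lim_{y\downarrow0}\frac{\sch X(iy,z)}{\sch V(iy,z)}
\]
exists and equals $\chi_X(z)$. The maps $d_z$, $z\in\cZ$, are ring homomorphisms $\cK\to\CC$, and the intersection of their kernels is zero.
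\item[(c)] For irreducible $X,Y\in\cC$, the fusion multiplicities are the unique finitely supported solution of the equations
\[
\sum_ZN_{XY}^Z\,d_z(Z)=d_z(X)\,d_z(Y),\qquad z\in\cZ .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Let $z\in\cZ_T$. Then $R_T(z)$ and $\wR_T(iy,z)$ are finite and non-zero. By Theorem \ref{th4.3}(a) and Lemma \ref{lem5.1}(b), for every $E\in\cR$,
\[
\frac{\sch\phi(E)(iy,z)}{\sch V(iy,z)}=\frac{N_{T,E}(iy,z)}{N_{T,1}(iy,z)}\longrightarrow\sch E(z).
\]
Hence $\ker\phi\subset I$. The opposite inclusion is Lemma \ref{lem5.2}. Together with Theorem \ref{th4.3}, this proves (a) and (b). Claim (c) follows from (b).
\end{proof}

Verlinde's original formulation is that the modular transformation diagonalizes fusion. In this form the statement does not require the supercharacters to span an invariant space. Put $(f|S)(\tau,z)=e^{-\pi i\ip zz/\tau}f(-1/\tau,z/\tau)$. The numerator $N_X=\wR\sch X$ is meromorphic for $\operatorname{Im}\tau>0$, by Theorem \ref{th4.3} and Lemma \ref{lem5.1}(a).

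\begin{corollary}\label{cor5.4}
Let $X,Y\in\cC$ and $\chi_X=\sum_\nu m_\nu e^\nu$. Then
\[
N_{X\bt Y}=\sum_\nu m_\nu\,\hat t_\nu N_Y,\qquad
(N_{X\bt Y}|S)(\tau,z)=\sum_\nu m_\nu\,(N_Y|S)(\tau,z-\nu).
\]
The operator in the second formula multiplies $e^\mu q^{\ip\mu\mu/2}$ by $\chi_X(-\mu)$, which equals $d_{-\mu}(X)$ if $-\mu\in\cZ$.
\end{corollary}
\begin{proof}
We have $\sum_\nu m_\nu\hat t_\nu(\wR\sch M(E))=\wR\sch M(\chi_XE)$. Indeed, this holds term by term in the expansions \eqref{1.3}, which converge when $\operatorname{Im}z$ lies deep in the appropriate chamber. The operators $\hat t_\nu$ commute with each other, so the first formula follows from \eqref{1.2} and Theorem \ref{th4.3}. The second follows from the identity $((\hat t_\nu f)|S)(\tau,z)=(f|S)(\tau,z-\nu)$.
\end{proof}

\begin{remark}\label{rem5.5}
If $T$ is maximal, then $D_T=1$ and \eqref{5.2} is a finite sum of classical theta functions. For $h^\vee>0$, the set $\cZ_T$ then consists of the usual Verlinde points of the defect zero algebra $\fg_T$. By \cite{KW16}, the modified supercharacters transform by the $S$-matrix of this algebra. So Verlinde's formula for that matrix describes only the quotient of $\cK$ by the common kernel of the $d_z$, $z\in\cZ_T$. The remaining strata supply the rest of the fusion rules.
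\end{remark}

\section{Examples: $\fg=s\ell_{m|n}$ and $\fg=D(2,1;a)$}

Let $\fg=s\ell_{m|n}$ with $m>n$, let $(a|b)=\operatorname{str}(ab)$, and let $K$ be a positive integer. Put $x_i=e^{\eps_i}$ and $y_j=e^{\delta_j}$. Up to the Weyl group, an isotropic set $T$ with $r$ elements equates the last $r$ of the $x_i$ with the last $r$ of the $y_j$. On $\fh_T$, supercharacters do not depend on these variables. The set $\cZ_T$ is defined by two conditions: the numbers $x_1,\dots,x_{m-r},y_1,\dots,y_{n-r}$ are distinct, and
\[
x_1^{K+m-n}=\dots=x_{m-r}^{K+m-n}.
\]
It is non-empty exactly when $r\ge n-K$. Thus the top stratum is present only for $K\ge n$. The stratum with $r=n$ gives the Verlinde ring of $s\ell_{m-n}$ at level $K$.

Next, let $\fg=D(2,1;a)$, with the simple roots $\al_1,\al_2,\al_3$ of \cite[Section 10]{KW17}. Let $\fg^\#$ be the sum of the two ideals with roots $\pm\al_2$ and $\pm\al_3$, at positive integer levels $k_2$ and $k_3$. These are the levels used there for the big $N=4$ superconformal algebra. The set $\cZ_\emptyset$ consists of the generic points of the lines
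\[
\al_i(z)\in\tfrac1{k_i}\ZZ\setminus\ZZ,\qquad i=2,3.
\]
All non-empty isotropic sets are conjugate to $T=\{\al_1\}$. The lattice $L_T$ is generated by $\al_2^\vee-\al_3^\vee$, whose square length is $2k$, where $k=k_2+k_3$. By \eqref{5.2},
\[
\sch X|_{\fh_T}=\prod_{j\ge1}(1-q^j)^{-1}\sum_{j\in\ZZ/2k\ZZ}m_j(X)\,\Theta_{j,k},
\]
where the $\Theta_{j,k}$ are the classical theta functions of degree $k$. By Theorem \ref{th4.3}, the map $X\mapsto\sum_jm_j(X)[j]$ is a ring homomorphism from $\cK$ to the group ring of $\ZZ/2k\ZZ$.

For $k_2=1$ this is the group law which is obtained from Verlinde's formula in \cite[Remark 12.5]{KW17}. In that case $\cZ_\emptyset$ is empty, so the homomorphism is injective by Theorem \ref{th5.3}. Hence this group law gives the actual fusion rules of the ordinary modules. For $k_2,k_3\ge2$ the lines of $\cZ_\emptyset$ enter the Verlinde formula as well.

\end{document}
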